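\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\ml}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sD}{\mathsf{D}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\rott}{rot}
\DeclareMathOperator{\tr}{tr}

\title{Small data shock formation and optimal lifespan estimates\\ for the two-dimensional nonlinear thermoelastic system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the quasilinear system of classical thermoelasticity with Fourier's law in $\mb{R}^2$. We prove that small data global existence fails for every isotropic material for which one explicit combination of elastic moduli does not vanish. This covers generic materials and all St.~Venant--Kirchhoff materials. There are smooth, compactly supported data of which every sufficiently small positive multiple produces a shock: strain, velocity and temperature stay small, while the gradient of the shear strain blows up. For data of size $\ep$ the lifespan $T_\ep$ satisfies $\ln T_\ep\simeq\ep^{-2}$, and we determine the constant, in the limit of concentrated data, from the radiation field of the linear shear wave. The solutions are rotationally equivariant, and the lower bound holds for all equivariant data and all isotropic materials. Thus heat conduction, which prevents small data singularities in one dimension, does not prevent them in the plane.

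\medskip
\noindent\textbf{AMS Classification (2020)} 35B44, 35L67, 35Q74, 74F05
\end{abstract}

\section{Introduction}
A homogeneous elastic body that conducts heat is described by its displacement $u=u(t,x)\in\mb{R}^n$, its temperature difference $\theta=\theta(t,x)\in\mb{R}$ and a free energy $\psi=\psi(G,\theta)$, where $G$ stands for $\nabla u$. We normalize the density and the reference temperature to one. Under Fourier's law $q=-\kappa\nabla\theta$ with $\kappa>0$, the balance laws of momentum and energy give the Cauchy problem
\begin{align}\label{Main}
\begin{cases}
u_{tt}=\divv\psi_G(\nabla u,\theta),\\
-(1+\theta)\,\partial_t\big(\psi_\theta(\nabla u,\theta)\big)=\kappa\Delta\theta,\\
(u,u_t,\theta)(0,x)=\ep\,(u_0,u_1,\theta_0)(x).
\end{cases}
\end{align}
For an isotropic material its linearization is the classical thermoelastic system
\begin{align}\label{Linear}
\begin{cases}
u_{tt}-a^2\Delta u-(b^2-a^2)\nabla\divv u+\gamma\nabla\theta=0,\\
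c_0\theta_t-\kappa\Delta\theta+\gamma\divv u_t=0,
\end{cases}
\qquad b>a>0,\ \ c_0>0,\ \ \gamma\neq0.
\end{align}
In \eqref{Linear} the potential part of $u$ is damped, whereas the solenoidal part is a free wave of speed $a$. Chen and Takeda \cite{CT} found the optimal large-time profiles of the potential part for $n=1,2,3$. With nonlinear problems in view, they asked how the elastic waves influence the large-time behavior.

Let us review what is known about \eqref{Main}; see also the monograph \cite{JR}. For $n=1$ small smooth solutions are global \cite{Sl,HT}, and singularities form from data with large gradients \cite{DH,HM}. For $n=3$, global small solutions were constructed by Racke \cite{R1} and Ponce and Racke \cite{PR} when the purely elastic quadratic terms are absent, and recently by Xu and Zhou \cite{XZ} under a null condition. Racke \cite{R2} proved blow-up in three dimensions for special nonlinearities that reduce the question to a purely hyperbolic one. For $n=2$, global solutions are known under symmetry assumptions that remove the shear waves \cite{JR}, and for a simplified model in which the shear waves solve a linear equation \cite{BC}. These results leave two questions open in the plane.
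\begin{itemize}
\item Does heat conduction keep small, smooth, localized disturbances of a genuine nonlinear material smooth for all time?
\item If not, which wave breaks, and when?
\end{itemize}

We show that for generic isotropic materials the answer to the first question is no. The shear wave breaks, at a time $T_\ep$ with
\begin{align*}
\exp(c\,\ep^{-2})\leqslant T_\ep\leqslant\exp(C\ep^{-2}).
\end{align*}
Nothing is assumed about the quadratic terms of \eqref{Main} or about the nonlinear thermal coupling. The time scale is that of a scalar wave equation with a cubic quasilinear term in two dimensions \cite{Ho,Al2}. Here, however, the system has quadratic terms that satisfy no null condition, the shock forms in the slower of two wave families, and heat propagates with infinite speed. The shock therefore cannot be isolated by a domain of dependence argument. The whole solution, including the waves that return to the origin and focus there, must be controlled for an exponentially long time and up to the singularity.

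The proof rests on two observations. Let $M(t)$ measure the compression of the outgoing shear characteristics. First, all other waves are bounded by small powers of $M$, in norms supplied by the thermal dissipation. Since $1/M$ tends to zero linearly in $\ep^2\ln t$, these bounds are integrable up to the shock. Second, the waves that reach the region $|x|\leqslant at/2$ before the shock forms have left the shear front while $M\lesssim\ln t$. A higher-order energy estimate in backward cones then keeps this region regular. No decay estimate for the thermoelastic semigroup is needed.

We use several known tools: John's wave decomposition \cite{Jo}, the inverse density of characteristics \cite{Hor,Ch}, Kawashima's transfer of dissipation \cite{Ka}, local energy estimates \cite{KSS,MS}, and weights adapted to the front, in the spirit of Alinhac \cite{Al1} and Speck \cite{Sp}. Section \ref{Sec-Results} states the results and Section \ref{Sec-Structure} sets up a bootstrap argument. It is closed in Sections \ref{Sec-Ext} and \ref{Sec-Int}, and the proof is completed in Section \ref{Sec-Proof}.

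\medskip
\noindent\textbf{Notations:} We write $r=|x|$, $\langle r\rangle=(1+r^2)^{1/2}$, $\partial=(\partial_t,\partial_r)$ and $g^{(k)}=\partial_t^kg$ for functions of $(t,r)$. The norm of $L^2(r\dd r)$ is $\|\cdot\|$, a subscript indicates the domain, and $\|g\|_{H^1}^2=\|g\|^2+\|g_r\|^2$. We use the overlapping zones
\begin{align*}
B=B_t:=\{r\leqslant at/2\},\qquad\Omega=\Omega_t:=\{r\geqslant at/4\},
\end{align*}
and the functions $\beta:=\ep t^{-1/2}$ and $\varpi:=(r+r^2)^{-1/2}$.

\section{Main results}\label{Sec-Results}
\subsection{Pretreatments by the rotational symmetry}
From now on $n=2$. We assume that $\psi$ is smooth near $(0,0)$, that
\begin{align}\label{Iso}
\psi(RGR^{\mathrm T},\theta)=\psi(G,\theta)\quad\mbox{for all }R\in O(2),
\end{align}
and that the linearization is \eqref{Linear}. Every frame-indifferent isotropic material satisfies \eqref{Iso}. Adding a linear combination of $1,\theta,\tr G,\det G$ to $\psi$ does not change \eqref{Main}, so we may assume
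\begin{align}\label{Quad}
\psi=\tfrac12a^2|G|^2+\tfrac12(b^2-a^2)(\tr G)^2-\gamma\theta\tr G-\tfrac12c_0\theta^2+O(|G|^3+|\theta|^3).
\end{align}
Let $W(p,s):=\psi\big(\big(\begin{smallmatrix}p&0\\ s&0\end{smallmatrix}\big),0\big)$ be the isothermal energy of plane waves. The decisive material constant is
\begin{align}\label{Def-m}
\mm:=W_{ssss}(0,0)-\frac{3\,W_{pss}(0,0)^2}{b^2-a^2}.
\end{align}

We call data \emph{admissible} if they belong to $\ml{C}_0^\infty(\mb{R}^2)$ and satisfy $u_j(Rx)=Ru_j(x)$ and $\theta_0(Rx)=\theta_0(x)$ for all $R\in SO(2)$. By the local theory \cite{Ka,JR}, for small $\ep$ there is a unique solution with $(u_t,\nabla u,\theta)\in\ml{C}([0,T_\ep),H^\infty)$ and with values in a fixed small neighborhood of the origin. Here $T_\ep$ is the maximal such time. By uniqueness, $\theta=\theta(t,r)$ and
\begin{align*}
u=u^p(t,r)\,e_r+u^s(t,r)\,e_\varphi,
\end{align*}
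which is the Helmholtz decomposition of $u$.

For the solution $u_{\rm lin}$ of \eqref{Linear} with data $(u_0,u_1,\theta_0)$, the field $u_{\rm lin}^se_\varphi$ is a free wave. By \cite[Section 6.2]{Hor} it has a smooth radiation field $F$ with $|\partial_y^kF(y)|\lesssim\langle y\rangle^{-1/2-k}$, and for large $t$
\begin{align}\label{Rad}
\begin{aligned}
\big|\partial^\alpha\big(r^{1/2}u^s_{\rm lin}-F(r-at)\big)\big|&\lesssim t^{-1}\langle r-at\rangle^{1/2-|\alpha|}&&\mbox{if }r\geqslant at/2,\\
|\partial_{t,x}^\alpha(u^s_{\rm lin}e_\varphi)|&\lesssim t^{-1-|\alpha|}&&\mbox{if }r\leqslant at/2.
\end{aligned}
\end{align}
We call $f:=F'$ the \emph{shear profile} of the data, and set
\begin{align*}
\tau_*(f):=\frac{2a^2}{\sup_y\big(-\mm f(y)f'(y)\big)}\in(0,\infty].
\end{align*}
By conservation of energy, $f\not\equiv0$ if $(u_0^s,u_1^s)\not\equiv0$. Since $f^2$ vanishes at $\pm\infty$, its derivative then takes both signs. Hence $\tau_*(f)<\infty$ whenever $\mm\neq0$ and $(u_0^s,u_1^s)\not\equiv0$.

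\subsection{Main result on blow-up and optimal lifespan estimates}
\begin{theorem}\label{Thm-Main}
Let $(u_0,u_1,\theta_0)$ be admissible data with shear profile $f$.
\begin{enumerate}
\item[(i)] For every material as above, $\liminf_{\ep\to0}\ep^2\ln T_\ep>0$.
\item[(ii)] Let $\mm\neq0$, $(u_0^s,u_1^s)\not\equiv0$ and $\eta\in(0,\frac12]$. There is $\ell_0$ such that for each $\ell\geqslant\ell_0$ and all sufficiently small $\ep>0$, the solution of \eqref{Main} with the data
\begin{align}\label{Dilated}
\ep\,\big(\ell^{-1/2}u_0(\ell x),\ \ell^{1/2}u_1(\ell x),\ \ell^{1/2}\theta_0(\ell x)\big)
\end{align}
has a finite lifespan, and
\begin{align*}
(1-\eta)\frac{\tau_*(f)}{\ell}\leqslant\ep^2\ln T_\ep\leqslant(1+\eta)\frac{\tau_*(f)}{\ell}.
\end{align*}
The singularity is a shear shock: with $C_*$ independent of $\ep$,
\begin{align}\label{Shock}
\sup_{t<T_\ep}\|(u_t,\nabla u,\theta)(t,\cdot)\|_{L^\infty}\leqslant C_*\ep,\qquad\limsup_{t\to T_\ep}\|\nabla\rott u(t,\cdot)\|_{L^\infty}=\infty.
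\end{align}
\end{enumerate}
\end{theorem}
\begin{remark}
The parameter $\ell$ is fixed before $\ep$ tends to zero. The data \eqref{Dilated} therefore tend to zero in $\ml{C}_0^\infty$. If $\mm\neq0$, no smallness condition in any weighted Sobolev space can imply global existence.
\end{remark}
\begin{remark}
The condition $\mm\neq0$ excludes exactly one value of the modulus $W_{ssss}(0,0)$. A St.~Venant--Kirchhoff material, with any thermal coupling, has $W=\frac{b^2}{2}\big(p+\frac{p^2+s^2}{2}\big)^2+\frac{a^2}{2}s^2$. Hence $\mm=-3a^2b^2/(b^2-a^2)$, which never vanishes.
\end{remark}

\subsection{Main result in terms of the shear profile}
Theorem \ref{Thm-Main} follows from a statement that involves only the shear profile. Put $h(y):=1+\ell\langle\ell y\rangle^{-2}$.
\begin{theorem}\label{Thm-Profile}
For $K\geqslant1$ and $\eta\in(0,\frac12]$ there is $\ell_0=\ell_0(\psi,\kappa,K,\eta)$ with the following property. Let $\ell\geqslant\ell_0$, and let the shear profile of some admissible data satisfy
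\begin{align}\label{Hyp}
\|f\|_{L^\infty(\mb{R})}+\ell\|f\|^2_{L^2(\mb{R})}\leqslant K,\qquad|f'(y)|\leqslant Kh(y).
\end{align}
Then $\ep^2\ln T_\ep\geqslant\min\{K/\ell,(1-\eta)\tau_*(f)\}$ for all small $\ep$. If moreover $\tau_*(f)\leqslant K/(2\ell)$, then $\ep^2\ln T_\ep\leqslant(1+\eta)\tau_*(f)$ and \eqref{Shock} hold for all small $\ep$.
\end{theorem}
\begin{proof}[Proof of Theorem \ref{Thm-Main}]
A small multiple of any admissible data satisfies \eqref{Hyp} with $K=1$ and $\ell=\ell_0$. This gives (i). The shear profile in \eqref{Dilated} is $f(\ell y)$, and $\tau_*(f(\ell\,\cdot))=\tau_*(f)/\ell$. So all hypotheses of Theorem \ref{Thm-Profile} hold with $K$ independent of $\ell$. This gives (ii).
\end{proof}
\begin{coro}
Let $\mm\neq0$. The admissible data for which $T_\ep<\infty$ for all small $\ep>0$ are dense among all admissible data in the energy norm $\|(\nabla u_0,u_1,\theta_0)\|_{L^2}$.
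\end{coro}
\begin{proof}
Given data with profile $f_0$, add the data \eqref{Dilated} with $\ep$ replaced by $\delta\ell^{1/2}$. Their energy norm is $O(\delta)$. The new profile is a multiple of $\delta^{-1}\ell^{-1/2}f_0(y)+f(\ell y)$, to which Theorem \ref{Thm-Profile} applies for large $\ell$ with $K$ independent of $\ell$.
\end{proof}

\section{Structure of the system and the bootstrap argument}\label{Sec-Structure}
\subsection{Pretreatment by the reduction to a radial system}
We identify $u$ with $(u^p,u^s)$ and put
\begin{align*}
v=u_t,\quad X=u_r,\quad Z=u/r,\qquad U=(v,X,Z,\theta),\quad P=(v^p,X^p,Z^p,\theta),\quad S=(v^s,X^s,Z^s).
\end{align*}
Then $X_t=v_r$, $Z_t=v/r$ and $Z_r=(X-Z)/r$. In the frame $(e_r,e_\varphi)$ the matrix $\nabla u$ has the columns $X$ and $(-Z^s,Z^p)$, and the components of $\nabla^2u$ are linear combinations of $X_r$ and $Z_r$. Hence \eqref{Main} becomes
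\begin{align}
v_t&=AX_r+A'Z_r+H\theta_r,\label{Mom}\\
c\,\theta_t-\kappa\Delta\theta&=E\cdot X_t+E'\cdot Z_t.\label{Heat}
\end{align}
The coefficients are smooth functions of $(X,Z,\theta)$, and $A$ is the Hessian of $\psi$ with respect to $X$. At $U=0$ we have $A=A'=\operatorname{diag}(b^2,a^2)$, $H=E=E'=(-\gamma,0)$ and $c=c_0$.

By \eqref{Iso} the system is invariant under $S\mapsto-S$. Every coefficient that occurs below is therefore even or odd in $S$, and the odd ones are $O(|S|)$. We refer to this fact as \emph{parity}.

The density $\frac12|u_t|^2+\psi-\theta\psi_\theta$ is comparable to $|U|^2$ by \eqref{Quad}, and \eqref{Main} gives
\begin{align}\label{Energy-Id}
\frac{\mathrm d}{\mathrm dt}\int_{\mb{R}^2}\Big(\frac12|u_t|^2+\psi-\theta\psi_\theta\Big)\dd x+\kappa\int_{\mb{R}^2}\frac{|\nabla\theta|^2}{(1+\theta)^2}\dd x=0.
\end{align}
Moreover $|u|^2\leqslant2\|X\|\|Z\|$, so that $|Z|\lesssim\|U\|/r$.

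\subsection{Wave decomposition}
The vector $V:=(v,X+Z/2)$ satisfies
\begin{align}\label{First-Order}
V_t+\ml{A}\Big(V_r+\frac{V}{2r}\Big)=\Big(H\theta_r+\frac{(A'-A)(X-Z)-\frac34AZ}{r},\ 0\Big),\qquad\ml{A}=\begin{pmatrix}0&-A\\-I&0\end{pmatrix}.
\end{align}
The eigenvalues $\lambda_1<\dots<\lambda_4$ of $\ml{A}$ are close to $-b,-a,a,b$, and $\lambda_{5-i}=-\lambda_i$. Let $\mathsf e_i$ be the unit eigenvector of $A$ for $\lambda_i^2$, close to $(1,0)$ for $i=1,4$ and to $(0,1)$ for $i=2,3$. Dual right and left eigenvectors of $\ml{A}$ are $\mathsf r_i=(-\lambda_i\mathsf e_i,\mathsf e_i)$ and $\mathsf l_i=\frac12(-\mathsf e_i/\lambda_i,\mathsf e_i)$. We define
\begin{gather*}
D_i:=\partial_t+\lambda_i\partial_r,\qquad w_i:=\mathsf l_i\cdot V_r,\qquad R_i:=\tfrac12\big(X^s+\tfrac12Z^s-v^s/\lambda_i\big)\ \ (i=2,3),\\
Y:=|w_1|+|w_4|+|\theta_r|+|\theta_t|,\qquad w_*:=|w_2|+|w_3|,\qquad\mathfrak g:=r^{-1}|U|(Y+w_*+r^{-1}).
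\end{gather*}
The outgoing shear wave $w_3$ is the one that blows up.

\begin{prop}\label{Prop-John}
For $r\geqslant1$ and small $U$,
\begin{align}\label{Der}
|\partial P|+|\theta_{rr}|\lesssim Y+|S|w_*+|U|/r,\qquad|\partial S|\lesssim w_*+|S|Y+|U|/r,
\end{align}
and $w_3$ may be omitted from the corresponding bound for $D_3P$. For $i=1,4$,
\begin{align}\label{Eq-P}
D_iw_i+\frac{\lambda_iw_i}{2r}=\Big(\frac{\gamma}{2\lambda_i(0)}+O(|U|)\Big)\theta_{rr}+O\big(Y^2+|w_2w_3|+|S|Yw_*+\mathfrak g\big).
\end{align}
For $i=2,3$,
\begin{align}
D_iw_i+\frac{\lambda_iw_i}{2r}+(\partial_r\lambda_i)w_i&=O\big(Yw_*+|S|(|w_2w_3|+Y^2+|\theta_{rr}|)+\mathfrak g\big),\label{Eq-S}\\
D_iR_i+\frac{\lambda_iR_i}{2r}&=O\big(|S|Y+|S|^2|w_{5-i}|+r^{-1}(|Z|+|S||U|)\big).\label{Eq-R}
\end{align}
Finally,
\begin{align}\label{Eq-Speed}
\partial_r\lambda_3=\Big(\frac{\mm}{2a}X^s+O(|U||S|+|Z|)\Big)w_3+O\big(Y+|S||w_2|+|U|/r\big).
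\end{align}
\end{prop}
\begin{proof}
We have $V_r=\sum_jw_j\mathsf r_j$, $\partial Z=O(|U|/r)$ and
\begin{align}\label{DiV}
D_iV=\sum_j(\lambda_i-\lambda_j)w_j\mathsf r_j+(H\theta_r,0)+O(|U|/r).
\end{align}
Since $w_1,w_4$ are even and $w_2,w_3$ are odd, parity and \eqref{Heat} give \eqref{Der}.

Differentiate \eqref{First-Order} in $r$ and apply $\mathsf l_i$. The left side of \eqref{Eq-P} is then the sum of $\mathsf l_i\cdot(H,0)\theta_{rr}$, a term $O(\mathfrak g)$, and a quadratic form in $(w,\partial\theta)$. With $\nabla$ the gradient in $V$, the coefficient of $w_j^2$ in this form is
\begin{align*}
(\lambda_i-\lambda_j)\big((\mathsf r_j\cdot\nabla)\mathsf l_i\big)\cdot\mathsf r_j-\mathsf l_i\cdot\big((\mathsf r_j\cdot\nabla)\ml{A}\big)\mathsf r_j=-\delta_{ij}\,\mathsf r_i\cdot\nabla\lambda_i,
\end{align*}
as one sees by differentiating $\mathsf l_i\ml{A}=\lambda_i\mathsf l_i$; compare \cite{Jo}. Parity now gives \eqref{Eq-P} and \eqref{Eq-S}.

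For \eqref{Eq-R}, insert \eqref{DiV} into $D_iR_i$, keeping the terms with $1/r$ from \eqref{First-Order}. The wave $w_i$ does not occur. The wave $w_j$ with $j=5-i$ enters through $D_iV$ with the factor $1+\lambda_j/\lambda_i=0$, and through $v^sD_i\lambda_i$ with a factor $O(|S|^2)$. The other terms are estimated by parity.

The function $\mathsf r_3\cdot\nabla\lambda_3$ is odd, so for \eqref{Eq-Speed} it suffices to find its linear part at $Z=0$, $\theta=0$, $X=(p,s)$. With $\alpha=W_{pss}(0,0)$, up to irrelevant terms,
\begin{align*}
\lambda_3^2=a^2+\alpha p+\Big(\frac{W_{ssss}(0,0)}2-\frac{\alpha^2}{b^2-a^2}\Big)s^2,\qquad\mathsf e_3=\Big(-\frac{\alpha s}{b^2-a^2},1\Big).
\end{align*}
The derivative of $\lambda_3^2$ along $\mathsf e_3$ is therefore $\mm s$ to first order.
\end{proof}

\subsection{Transfer of the thermal dissipation}
For $k=1,2$ put
\begin{align*}
F_k:=|U||\partial P^{(k-1)}|+|S||\partial S^{(k-1)}|+(k-1)|\partial U||U^{(1)}|.
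\end{align*}
By parity, $\partial_t^{k-1}(u^pe_r,\theta)$ solves \eqref{Linear} with right sides $O(F_k)$. In particular,
\begin{align}\label{Lap}
|\Delta\theta^{(k-1)}|\lesssim|P^{(k)}|+F_k.
\end{align}
\begin{prop}\label{Prop-Diss}
Let $\sigma(t,r)$ be bounded and compactly supported in time, with $\sigma$ and $\nabla_x\sigma$ Lipschitz. Put $\Theta=\sigma\theta^{(k-1)}$. Then, in space-time $L^2$ norms,
\begin{align*}
\|\sigma P^{(k)}\|+\|\sigma\partial_r\divv u^{(k-1)}\|&\lesssim\|\nabla\Theta\|+\min\{\|\nabla\Theta_t\|,\|\Delta\Theta\|\}+\|\sigma F_k\|\\
&\quad+\|(|\partial\sigma|+|\Delta\sigma|)P^{(k-1)}\|+\|\sigma_r\theta_r^{(k-1)}\|.
\end{align*}
\end{prop}
\begin{proof}
The function $\mathsf d=\sigma\divv u^{(k-1)}$ and the rotation-free field $\mathsf v=\sigma\,\partial_t^{k-1}v^p\,e_r$ satisfy
\begin{align*}
\mathsf d_t-\divv\mathsf v=g_1,\qquad\mathsf v_t-b^2\nabla\mathsf d+\gamma\nabla\Theta=g_2,\qquad c_0\Theta_t-\kappa\Delta\Theta+\gamma\divv\mathsf v=g_3,
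\end{align*}
where $g$ is bounded by the last three terms of the assertion. Take the space-time Fourier transform, with variables $(\xi_0,\xi)$. We claim that
\begin{align*}
(|\xi_0|+|\xi|)(|\widehat{\mathsf d}|+|\widehat{\mathsf v}|)+|\xi_0\widehat\Theta|\lesssim|\xi|\min\{\langle\xi_0\rangle,\langle\xi\rangle\}|\widehat\Theta|+|\widehat g|.
\end{align*}
If $|\xi_0|\ll|\xi|$ or $|\xi_0|\gg|\xi|$, the first two equations bound $\widehat{\mathsf d}$ and $\widehat{\mathsf v}$, and the third then bounds $\xi_0\widehat\Theta$. If $|\xi_0|\simeq|\xi|$, the third equation bounds $|\xi||\widehat{\mathsf v}|$, and the first then bounds $\xi_0\widehat{\mathsf d}$. Plancherel's theorem concludes the proof.
\end{proof}

\subsection{The bootstrap assumptions}
Assume \eqref{Hyp}. We choose, in this order, large constants $K_1,K_2,K_3$, a large $\ell$, a large time $t_0$ and a small $\ep$. Our conventions for constants are as follows.
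\begin{itemize}
\item $C$ depends only on $\psi,\kappa,K$, and $C_j$ may also depend on $K_1,\dots,K_j$. From now on $\lesssim$ and $O(\cdot)$ refer to $C_3$.
\item $C_*$ may in addition depend on $\ell$ and on the data. No constant depends on $t_0$ or $\ep$.
\item $o(1)$ is a quantity that these choices make uniformly as small as we please. The required size of $\ell$ depends on the data only through $K$.
\end{itemize}

Set $\tau(t):=\ep^2\ln(t/t_0)$, define $T_\sharp$ by $\tau(T_\sharp)=K/\ell$, and put $L:=\int_0^{aT_\sharp}\varpi\dd r$. Then $\ep^2L\leqslant C/\ell=o(1)$. Let $\ml{X}(t,y)$ be the $3$-characteristic with $\ml{X}(t_0,y)=at_0+y$, and put
\begin{align*}
\mu:=\partial_y\ml{X}>0,\qquad\Sigma:=\{r=\ml{X}(t,y):|y|\leqslant1\},\qquad M(t):=\sup_{t_0\leqslant t'\leqslant t,\ |y|\leqslant1}\frac1{\mu(t',y)}.
\end{align*}
With $q(t):=\|(P_t,\theta_r)\|_{H^1(B)}$, $\ml{Y}(t):=\sup_\Omega r^{1/2}Y$ and $\ml{T}(t):=\sup_\Omega r^{1/2}|\partial\theta|$, we define
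\begin{align*}
\ml{I}(t)^2&:=\sup_{[t_0,t]}\|(U_t,\theta_r)\|^2_{H^1(B)}+\int_{t_0}^t\big(q^2+L^{-1}\|\varpi^{1/2}U_t\|_B^2\big)\dd t',\\
\ml{N}(t)^2&:=\sup_{[t_0,t]}\|(Y,w_2)\|_\Omega^2+\int_{t_0}^t\big(\|Y\|_\Omega^2+\ml{Y}^2\big)\dd t'+\Big(\int_{t_0}^t\ml{T}^4\dd t'\Big)^{1/2}.
\end{align*}
Let $T<\min\{T_\ep,T_\sharp\}$. We assume for $t_0\leqslant t'\leqslant t\leqslant T$ that
\begin{gather}
|U|\leqslant K_1\ep\langle r\rangle^{-1/3},\tag{B1}\label{B1}\\
\ml{I}(t)\leqslant\ep,\tag{B2}\label{B2}\\
\begin{gathered}
r^{1/2}|S|\leqslant K_1\ep\ \mbox{ in }\Omega,\qquad r^{1/2}|w_3|\leqslant K_1\ep\ \mbox{ in }\Omega\setminus\Sigma,\\
\mu\leqslant K_1\ \mbox{ and }\ \mu r^{1/2}|w_3|\leqslant K_1\ep h(y)\ \mbox{ in }\Sigma,
\end{gathered}\tag{B3}\label{B3}\\
M(t')\ln(t/t')\leqslant10\ln(t/t_0),\tag{B4}\label{B4}\\
\ml{N}(t)\leqslant K_2\ep M(t)^{1/20},\qquad r^{1/2}(|w_1|+|w_2|+|w_4|)\leqslant K_3\ep M(t)^{1/3}\ \mbox{ in }\Omega.\tag{B5}\label{B5}
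\end{gather}
We shall improve each right side by the factor $\frac12$.

We first record the state at $t=t_0$. On $[0,t_0]$ the solution equals $\ep$ times the linear solution, up to an error of order $\ep^2$ in every Sobolev norm. The potential part of the linear solution tends to zero in every Sobolev norm as $t\to\infty$, at the level of $(u_t,\nabla u,\theta)$. Indeed, its energy at each frequency is nonincreasing, and the characteristic roots have negative real parts for $\xi\neq0$ \cite[Proposition 3.1]{CT}. Together with \eqref{Rad} this gives, at $t=t_0$,
\begin{align}\label{Init}
\begin{gathered}
\|U\|^2\leqslant C\ep^2/\ell,\qquad\|(U^{(1)},U^{(2)})\|\leqslant C_*\ep,\qquad\ml{I}+\ml{N}=o(1)\ep,\\
r^{1/2}(|P|+|R_2|+|w_1|+|w_2|+|w_4|)=o(1)\ep,\\
r^{1/2}R_3=\ep\big(f(r-at_0)+o(1)\big),\qquad r^{1/2}w_3=\ep\big(f'(r-at_0)+o(1)\big),
\end{gathered}
\end{align}
where the pointwise statements hold in $\Omega$. Thus \eqref{B1}--\eqref{B5} hold for $T$ close to $t_0$. By \eqref{Energy-Id},
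\begin{align}\label{Basic}
\|U(t)\|^2+\int_{t_0}^t\|\theta_r\|^2\dd t'\leqslant C\ep^2/\ell,\qquad|Z|\leqslant C\ep/r.
\end{align}

\subsection{First consequences}
\begin{prop}\label{Prop-Elliptic}
In $B$ we have
\begin{align}\label{Int-Point}
|U|\leqslant C\ep\langle r\rangle^{-1/2},\qquad|\partial U|\leqslant C\ep\varpi^{1/2},\qquad|\partial P|\leqslant C(q\varpi^{1/2}+\ep^2\varpi).
\end{align}
For $k=1,2$, with all norms taken over $B$,
\begin{align}
\|\partial U^{(k-1)}\|+\|\theta_{rr}^{(k-1)}\|&\leqslant C\sum_{0\leqslant j\leqslant k}\|U^{(j)}\|,\label{Ell-a}\\
\|\varpi^{1/2}\partial U^{(k-1)}\|+\ep^{-1}\|F_k\|&\leqslant C\sum_{1\leqslant j\leqslant k}\big(\|\varpi^{1/2}U^{(j)}\|+\|\theta_r^{(j-1)}\|_{H^1}\big),\label{Ell-b}\\
\|\partial P^{(k-1)}\|&\leqslant C\big(\|P^{(k)}\|+\|\theta_r^{(k-1)}\|+\|F_k\|\big),\label{Ell-c}
\end{align}
and $\|\theta^{(k-1)}_{rr}\|\leqslant C\|\Delta\theta^{(k-1)}\|$.
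\end{prop}
\begin{proof}
Since $X_r+Z_r=r^{-2}(r^3Z_r)_r$, we have
\begin{align*}
Z_r=r^{-3}\int_0^r r'^2(X_r+Z_r)\dd r',\qquad\theta_r/r=r^{-2}\int_0^rr'\Delta\theta\dd r'.
\end{align*}
By Hardy's inequality both averaging operators are bounded on $L^2(B)$. The first is also bounded in the norm $\|\varpi^{1/2}\cdot\|$, and in the sup norms with weights $1$, $\varpi^{-1/2}$ and $\varpi^{-1}$. By \eqref{Mom},
\begin{align*}
A(0)(X_r+Z_r)^{(k-1)}=v^{(k)}-H(0)\theta_r^{(k-1)}+O\big(|U||\partial U^{(k-1)}|+(k-1)|\partial U||U^{(1)}|\big),
\end{align*}
and the error in the first component is $O(F_k)$. Terms with the small factor $|U|$ are absorbed. We also use the elementary inequalities
\begin{align*}
|g|\leqslant C\varpi^{1/2}\|g\|_{H^1},\qquad\|g_r\|\leqslant C(\|g\|+\|g_{rr}\|),\qquad\|\varpi^{(j+1)/2}g\|\leqslant C\|\varpi^{j/2}(g,g_r)\|\ \ (j=0,1).
\end{align*}
For $k=1$, these facts and \eqref{B2} give $|\partial U|\leqslant C\ep\varpi^{1/2}$ and $\|\partial U\|\leqslant C\ep$. The bound for $|U|$ follows from \eqref{Basic}. The bound for $|\partial P|$ follows from $|S||\partial S|\leqslant C\ep^2\varpi$. The norm estimates follow in the same way, using \eqref{Lap} and $|\partial U||U^{(1)}|\leqslant C\ep\varpi^{1/2}|U^{(1)}|$.
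\end{proof}
In particular, the parts of \eqref{B1}, \eqref{B3} and \eqref{B5} that concern $B$ already hold with $C$ in place of $K_j$. It remains to improve them for $r\geqslant at/2$.

Most error terms in $\Omega$ will be measured by the rate
\begin{align*}
\rho(t):=M^{1/3}\big(t^{-1/2}\ml{Y}+t^{-4/3}\big)+t^{-1}\ml{Y}^2+\beta^2M^{2/3}.
\end{align*}
The point is that $\rho$ is integrable, however large $M$ becomes.
\begin{prop}\label{Prop-Rate}
We have
\begin{align}\label{Rate}
\int_{t_0}^T\rho\dd t=o(1),\qquad\int_{t_0}^t\beta^2M\dd t'\leqslant\frac C\ell\big(1+\ln M(t)\big),\qquad M(t')\leqslant\frac{10\,t\ln t}{t-t'}.
\end{align}
The strip $\Sigma$ has width at most $2K_1$ and lies in $|r-at|\lesssim1+\ep t^{2/3}$. On any segment of length at most one in $\Omega$, either at fixed time or along an $i$-characteristic with $i\neq3$,
\begin{align}\label{Flux}
\|r^{1/2}w_3\|_{L^p}\leqslant C_1\ep(\ell M)^{1-1/p}\qquad(1\leqslant p\leqslant2),
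\end{align}
where the norm refers to arc length and $M$ is evaluated at the latest time on the segment.
\end{prop}
\begin{proof}
Let $I_j=\{2^j\leqslant M<2^{j+1}\}$. By \eqref{B4}, $\int_{I_j}t^{-1}\dd t\leqslant10\cdot2^{-j}\ln(T/t_0)\leqslant C2^{-j}\ell^{-1}\ep^{-2}$. This gives the second estimate in \eqref{Rate} and $\int\beta^2M^{2/3}\dd t\lesssim1/\ell$. By \eqref{B5} and the Cauchy--Schwarz inequality,
\begin{align*}
\int_{I_j}M^{1/3}t^{-1/2}\ml{Y}\dd t\lesssim\ell^{-1/2}2^{j(\frac13-\frac12+\frac1{20})},\qquad\int_{I_j}t^{-1}\ml{T}^2\dd t\lesssim\ep\,2^{j(-\frac12+\frac1{10})}.
\end{align*}
Both bounds are summable, and $t^{-1}\ml{Y}^2\lesssim t^{-1}\ml{T}^2+\beta^2M^{2/3}$. Since $M\leqslant20$ for $t\leqslant(t_0T)^{1/2}$,
\begin{align*}
\int_{t_0}^TM^{1/3}t^{-4/3}\dd t\lesssim t_0^{-1/3}+(t_0T)^{-1/6}\ln(T/t_0)\lesssim t_0^{-1/3}.
\end{align*}
The third estimate in \eqref{Rate} is immediate from \eqref{B4}. The position of $\Sigma$ follows from $|\lambda_3-a|\lesssim|U|$ and \eqref{B1}. In $\Sigma$, arc length on the segments in question is comparable to $\mu\dd y$. Hence \eqref{Flux} follows from \eqref{B3} and $\int_{-1}^1h^p\dd y\leqslant C\ell^{p-1}$.
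\end{proof}

\section{Estimates in the exterior zone}\label{Sec-Ext}
In Subsection \ref{Sub-Shear} we integrate along the shear characteristics and improve \eqref{B1}, \eqref{B3} and \eqref{B4}. Subsections \ref{Sub-L2} and \ref{Sub-Damp} treat the damped waves and improve \eqref{B5}.

\subsection{The shear waves}\label{Sub-Shear}
\begin{prop}\label{Prop-Shear}
Put $\mathfrak s(y):=\mm f(y)f'(y)/(2a^2)$. In $\Sigma$ we have $\mu r^{1/2}w_3=\ep(f'(y)+o(1)h(y))$. Moreover, there is a function $\widehat\mu=(1+o(1))\mu$ such that
\begin{align}\label{Mu}
\widehat\mu(t_0,y)=1,\qquad\partial_\tau\widehat\mu=\mathfrak s(y)+o(1)\ell.
\end{align}
The assumptions \eqref{B1}, \eqref{B3}, \eqref{B4} are improved, and $r^{1/2}|w_2|=o(1)\ep M^{1/3}$ for $r\geqslant at/2$.
\end{prop}
\begin{proof}
\emph{Amplitudes.} By \eqref{Eq-R} and \eqref{Basic},
\begin{align*}
|D_3(r^{1/2}R_3)|\lesssim\ep\rho,\qquad|D_2(r^{1/2}R_2)|\lesssim\ep\rho+\ep\beta|w_3|\mathbf 1_\Sigma.
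\end{align*}
Start from a point with $r\geqslant at/2$. The backward $3$-characteristic reaches $t=t_0$ or $r=at/2$, where \eqref{Init} or \eqref{Int-Point} applies. The backward $2$-characteristic reaches $t=t_0$ and crosses $\Sigma$ at most once, in a time $O(1)$. Hence \eqref{Rate} and \eqref{Flux} give $r^{1/2}|R_3|\leqslant C\ep$ and $r^{1/2}R_2=o(1)\ep$. It follows that $r^{1/2}|S|\leqslant C\ep$. Since $X^s=R_2+R_3-Z^s/2$, we also obtain
\begin{align}\label{Xs}
r^{1/2}X^s=\ep\big(f(y)+o(1)\big)\quad\mbox{in }\Sigma.
\end{align}

\emph{The outgoing wave.} By \eqref{Der}, the right side of \eqref{Eq-S} is $O(\rho|w_3|+\rho\,\ep r^{-1/2})$. Outside $\Sigma$ we have $|\partial_r\lambda_3|\lesssim\rho$, and so $|D_3(r^{1/2}w_3)|\lesssim\ep\rho$. As $h\leqslant2$ for $|y|\geqslant1$, this gives $r^{1/2}|w_3|\leqslant C\ep$ there. In $\Sigma$ we use $D_3\mu=\mu\,\partial_r\lambda_3$ to get $|D_3(\mu r^{1/2}w_3)|\lesssim\ep\rho h$. This proves the first assertion. Inserting it and \eqref{Xs} into \eqref{Eq-Speed}, and using $r=at(1+o(1))$, we find
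\begin{align*}
D_3\mu=\ep^2t^{-1}\big(\mathfrak s(y)+o(1)\ell\big)+O(\rho)\mu.
\end{align*}
An integrating factor $1+o(1)$ removes the last term, which gives \eqref{Mu}. Since $|\mathfrak s|\leqslant C\ell$ and $\tau\leqslant K/\ell$, we have $\mu\leqslant C$. Thus \eqref{B3} is improved if $K_1$ is large.

\emph{The compression.} Let $t'<t$. If $M(t')\leqslant4$, the improved form of \eqref{B4} is trivial. Otherwise $M(t')=1/\mu(t'',y)$ for some $t''\leqslant t'$ and $y$ with $\widehat\mu(t'',y)\leqslant\frac13$. By \eqref{Mu},
\begin{align}\label{Steep}
-\mathfrak s(y)\geqslant\frac1{2\tau(t)}\geqslant\frac{\ell}{2K},
\end{align}
and so $\partial_\tau\widehat\mu\leqslant-1/(4\tau(t))$ on this characteristic. As $\widehat\mu(t,y)>0$, we get $M(t')(\tau(t)-\tau(t'))\leqslant5\tau(t)$. This improves \eqref{B4}.

\emph{The incoming wave.} By \eqref{Eq-S},
\begin{align*}
|D_2(r^{1/2}w_2)|\lesssim\ep\rho M^{1/3}+\mathbf 1_\Sigma\,r^{1/2}|w_3|\big(\beta M^{1/3}+t^{-1/2}\ml{T}\big).
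\end{align*}
Use \eqref{Flux} with $p=1$ and $p=\frac43$, and the $L^4$ bound for $\ml{T}$. The crossing of $\Sigma$ contributes $O(\ep^2M^{1/3}+\ep^2\ell^{1/4}M^{1/4+1/20})$. Since $\frac14+\frac1{20}<\frac13$, we obtain $r^{1/2}|w_2|=o(1)\ep M^{1/3}$.

\emph{The amplitude of $P$.} Let $t_1=\max\{t_0,t-1\}$. By \eqref{Rate}, $M(t_1)\lesssim t\ln t$. We bound $|P|$ by the integral of $|P|+|P_r|$ over a unit interval. By \eqref{Der} and \eqref{Flux}, $r^{1/2}|P|\lesssim\ep(t\ln t)^{1/20}$ at time $t_1$. Next we integrate $|D_3P|\lesssim Y+|S||w_2|+|U|/r$ from $t_1$ to $t$. A dyadic decomposition in $t-t'$ gives
\begin{align*}
\int_{t_1}^t\ml{Y}\dd t'\lesssim\ep\sum_{j\geqslant0}2^{-j/2}(2^jt\ln t)^{1/20}\lesssim\ep(t\ln t)^{1/20},
\end{align*}
and $\int_{t_1}^t\beta M^{1/3}\dd t'\lesssim1$. Hence $|P|\lesssim\ep r^{-1/2}(t\ln t)^{1/20}=o(1)\ep r^{-1/3}$, which improves \eqref{B1}.
\end{proof}

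\subsection{Energy estimates for the remaining waves}\label{Sub-L2}
The energy of $w_3$ may be as large as $\ep^2\ell M$. The other waves are much smaller, because their equations do not contain $w_3^2$.
\begin{prop}\label{Prop-L2}
All terms of $\ml{N}(t)^2$, with $\ml{Y}$ replaced by $\ml{T}$, are bounded by $C_1\ep^2M(t)^{1/10}$.
\end{prop}
\begin{proof}
The integrals $\iint$ are taken over $\Omega$, from $t_0$ to $t$, with respect to $r\dd r\dd t'$. Put $\mathsf n=Y+|w_2|$ and
\begin{align*}
\mathfrak R:=(Y+|S||w_2|)\mathsf n^2+|w_3|\big(Y|w_2|+|S|\mathsf n^2\big)+(|U|+t^{-1})Y^2+\mathfrak g\,\mathsf n+r^{-2}|U|^2.
\end{align*}
We first show that
\begin{align}\label{Rem}
\iint\mathfrak R=o(1)\ep^2M^{1/10},\qquad\iint|S|^2w_*^2\leqslant C_1\ep^2M^{1/10}.
\end{align}
Leave aside the terms with $w_3$ in $\Sigma$. The spatial integral of the rest of $\mathfrak R$ is at most a constant times
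\begin{align*}
\rho(\|\mathsf n\|^2+\ep^2)+\beta\|Y\|\|w_2\|+o(1)\|Y\|^2.
\end{align*}
By \eqref{Flux} with $p=1$, and since $t\beta^2=\ep^2$, the terms left aside contribute at most a constant times
\begin{align*}
t\beta\,\sup_\Sigma\big(Y|w_2|+\beta\mathsf n^2+\ep t^{-4/3}\mathsf n\big)\lesssim\ep^2\rho.
\end{align*}
Now \eqref{B5} and \eqref{Rate} give the first estimate in \eqref{Rem}. In the second, $w_2$ contributes $\int\beta^2\|w_2\|^2$ and $w_3$ outside $\Sigma$ contributes $\int\beta^2\|U\|^2$, up to constants. Both are $o(1)\ep^2M^{1/10}$. By \eqref{Flux} with $p=2$, the strip contributes at most $C_1\ep^2\ell\int\beta^2M\leqslant C_1\ep^2(1+\ln M)$.

Let $\sigma=\sigma(r/t)$ be smooth and nondecreasing, with $\sigma=0$ for $r\leqslant at/4$ and $\sigma=1$ for $r\geqslant at/2$. We differentiate
\begin{align*}
\int\sigma^2\Big(b^2(w_1^2+w_4^2)+w_2^2+\frac{c_0}2\theta_r^2\Big)r\dd r
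\end{align*}
in time, using \eqref{Eq-P}, \eqref{Eq-S} and the following form of \eqref{Heat}:
\begin{align}\label{Heat-w}
c_0\theta_t=\frac{c_0}{c}\kappa\Delta\theta-\gamma b(w_1-w_4)+O\big(|U|Y+|S|w_*+|U|/r\big).
\end{align}
The linear terms $\gamma b(w_4-w_1)\theta_{rr}$ and $\gamma b(w_1-w_4)\Delta\theta$ cancel up to $O(Y^2/t)$. Derivatives of $\sigma$ produce $O(Y^2/t)$ and the term $w_2^2D_2\sigma^2\leqslant0$. All other terms are $O(\mathfrak R)$ or $\sigma^2|\Delta\theta|\,O(|U|Y+|S|w_*+|U|/r)$, with constants $C$. Therefore
\begin{align}\label{Step1}
\sup\|\sigma(w_1,w_2,w_4,\theta_r)\|^2+\int\|\sigma\Delta\theta\|^2\dd t'\leqslant C_1\ep^2M^{1/10}.
\end{align}

Next we apply Proposition \ref{Prop-Diss} with $k=1$ and the weight
\begin{align}\label{Time-Cut}
\varsigma(t'):=\min\{1,t'-t_0,t-t'\}_+.
\end{align}
Its right side is controlled by \eqref{Basic}, \eqref{Rem} and \eqref{Step1}, and in $B$ by \eqref{B2}, \eqref{Lap} and \eqref{Ell-b}. Its left side controls $v_r^p$ and $\partial_r\divv u$, hence $w_1$ and $w_4$. On the two end intervals, where $\varsigma<1$, we use \eqref{Step1} directly. Together with \eqref{Heat-w} this gives $\int\|Y\|^2_\Omega\dd t'\leqslant C_1\ep^2M^{1/10}$.

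Finally, the time derivative of \eqref{Heat} is
\begin{align*}
(c\,\theta_t)_t-\kappa\Delta\theta_t=(E\cdot v_t)_r+(E_t\cdot v_r-E_r\cdot v_t)+r^{-1}(E'\cdot v)_t.
\end{align*}
The middle term on the right is a Jacobian, so it contains no square $w_j^2$. By parity its product with $\theta_t$ is $O(\mathfrak R)$. Also $|E\cdot v_t|\leqslant C(Y+|S|w_*+|U|/r)$. Testing with $\sigma^2\theta_t$, we obtain
\begin{align*}
\sup\|\sigma\theta_t\|^2+\int\|\sigma\theta_{tr}\|^2\dd t'\leqslant o(1)\ep^2+C\iint\big(Y^2+|S|^2w_*^2+\mathfrak R\big)\leqslant C_1\ep^2M^{1/10}.
\end{align*}
The $L^2$ and $L^4$ bounds for $\ml{T}$ follow from $r|g|^2\leqslant2\|g\|\|g_r\|$ on $r\geqslant at/2$, applied to $g=\theta_r$ and $g=\theta_t$.
\end{proof}

\subsection{Pointwise estimates for the pressure waves}\label{Sub-Damp}
\begin{prop}\label{Prop-Damp}
The assumption \eqref{B5} is improved.
\end{prop}
\begin{proof}
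Let $i\in\{1,4\}$, $j=5-i$ and $d=\gamma^2/(2\kappa)$. Eliminating $\theta_{rr}$ from \eqref{Eq-P} by \eqref{Heat-w} produces the linear terms $-dw_i+dw_j$. The second is essentially a derivative along the $i$-characteristic. Indeed, $J:=\mathsf l_j(0)\cdot V$ is a linear function of $P$, and \eqref{DiV} gives
\begin{align}\label{Damped}
D_iw_i+dw_i=\frac{d}{2\lambda_i(0)}D_iJ+\mathfrak q_0+\mathfrak q_1,\qquad|\mathfrak q_0|\leqslant C|\partial\theta|,
\end{align}
where
\begin{align*}
|\mathfrak q_1|\lesssim Y^2+\big(|U|+r^{-1}+|S||w_2|\big)Y+\big(|S|Y+|w_2|\big)|w_3|+\beta w_*+|U|/r.
\end{align*}
Given $(t,r)$ with $r\geqslant at/2$, we integrate \eqref{Damped} from $t_1=\max\{t_0,(1-c_1)t\}$ to $t$. The constant $c_1>0$ is so small that the characteristic stays in $\Omega$ and its radius stays comparable to $r$.

Let $I\subset[t_1,t]$ have length at most one. By \eqref{Rate}, $\|Sw_2\|_{L^2(I)}\lesssim\beta^2(t\ln t)^{1/3}=o(1)$. Using \eqref{B5}, and \eqref{Flux} with $p=1$ and $p=\frac43$, we get along the characteristic
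\begin{align*}
r^{1/2}\int_I|\mathfrak q_1|\dd t'\lesssim o(1)\|\ml{Y}\|_{L^2(I)}+\ep\beta M(t)^{1/3}+\ep t^{-5/6}.
\end{align*}
For the term with $J$, an integration by parts gives
\begin{align*}
\int_{t_1}^t\mathrm e^{-d(t-t')}D_iJ\dd t'=\mathrm e^{-d(t-t_1)}\big(J(t)-J(t_1)\big)+d\int_{t_1}^t\mathrm e^{-d(t-t')}\big(J(t)-J(t')\big)\dd t'.
\end{align*}
We compare the values $J(t)$ and $J(t')$ on the characteristic with the averages of $J$ over $[r,r+1]$ at the times $t$ and $t'$. This uses only spatial integrals of $|\partial J|$. By \eqref{Der} and \eqref{Flux},
\begin{align*}
r^{1/2}|J(t)-J(t')|\leqslant\langle t-t'\rangle\Big(C\|Y(t)\|_\Omega+C\|Y(t')\|_\Omega+C\int_{t'}^t\|Y\|_\Omega+C_3\ep\big(\beta M(t)^{1/3}+t^{-5/6}\big)\Big).
\end{align*}
The boundary terms at $t_1$ are estimated by \eqref{Init} if $t_1=t_0$. Otherwise they are exponentially small in $t$, because $M(t_1)\lesssim\ln t$. Altogether,
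\begin{align*}
r^{1/2}|w_i(t,r)|&\leqslant C\|Y(t)\|_\Omega+C\Big(\int_{t_0}^t\mathrm e^{-d(t-t')/2}\big(\|Y\|_\Omega^2+\ml{T}^2+o(1)\ml{Y}^2\big)\dd t'\Big)^{1/2}\\
&\quad+C_3\ep\big(\beta M^{1/3}+t^{-5/6}\big)+o(1)\ep\,\mathrm e^{-d(t-t_0)/2}.
\end{align*}
By Proposition \ref{Prop-L2}, the right side is at most $C_1\ep M^{1/3}$, and its $L^2$ norm over $[t_0,t]$ is at most $C_1\ep M(t)^{1/20}$. The pointwise bound for $w_2$ was proved in Proposition \ref{Prop-Shear}. It remains to choose $K_2$ and $K_3$ large.
\end{proof}

\section{Estimates in the interior zone}\label{Sec-Int}
We now improve \eqref{B2}. This requires two derivatives of $U$, which cannot be bounded uniformly near the shock. We therefore localize to a backward cone that meets $\Sigma$ only while $M\lesssim\ln t$.

\subsection{Three multiplier identities}
Fix $k\in\{1,2\}$, and write $z=u^{(k)}$, $\vartheta=\theta^{(k)}$, $\phi=r^{1/2}z$ and $\phi_i=\mathsf l_i\cdot(\phi_t,\phi_r)$. Note that $U^{(k)}=(z_t,z_r,z/r,\vartheta)$ and $|z|\leqslant|U^{(k-1)}|$. By parity, the commutator terms and the terms with differentiated coefficients in the identities below are bounded by
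\begin{align*}
Q&:=\big(|\partial P|+|S||\partial S|\big)|\partial U^{(k-1)}||U^{(k)}|+|\partial S|\big(|\partial P^{(k-1)}||U^{(k)}|+|\partial U^{(k-1)}||P^{(k)}|\big)\\
&\quad+(k-1)|\partial U|^2|U^{(1)}||U^{(2)}|.
\end{align*}

\emph{Energy.} Apply $\partial_t^k$ to the two equations in \eqref{Main}, and multiply them by $u^{(k+1)}$ and $\vartheta/(1+\theta)$. The coupling terms $\pm\vartheta\,\psi_{G\theta}:\nabla u^{(k+1)}$ cancel, and we get
\begin{align}\label{Id-A}
\partial_t(re)+\partial_r\Big(rj-\frac{\kappa r\vartheta\vartheta_r}{1+\theta}\Big)+\frac\kappa2r\vartheta_r^2\lesssim r\big(Q+\theta_r^2\vartheta^2\big),
\end{align}
where, in Cartesian notation,
\begin{align*}
e&=\tfrac12\big(|u^{(k+1)}|^2+\psi_{GG}(\nabla u^{(k)},\nabla u^{(k)})-\psi_{\theta\theta}\vartheta^2\big)\simeq|U^{(k)}|^2,\\
j&=-u^{(k+1)}\cdot\big(\psi_{GG}\nabla u^{(k)}+\psi_{G\theta}\vartheta\big)e_r.
\end{align*}

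\emph{Momentum.} By \eqref{Mom},
\begin{align}\label{Phi}
\phi_{tt}-A\phi_{rr}+\tfrac34r^{-2}A\phi=r^{1/2}\big(H\vartheta_r+(A'-A)(z/r)_r+\mbox{commutator terms}\big).
\end{align}
Let $g(t,r)\geqslant0$. Multiplying by $g\phi_r$ gives
\begin{align}\label{Id-B}
\begin{aligned}
&\partial_t(g\phi_t\cdot\phi_r)-\partial_r\Big(\frac g2\big(|\phi_t|^2+A\phi_r\cdot\phi_r-\tfrac34r^{-2}A\phi\cdot\phi\big)\Big)+\ml{M}[g]\\
&\qquad\lesssim gr\big(Q+(|P^{(k)}|+|S||U^{(k)}|)|\vartheta_r|+r^{-1}|U||U^{(k)}|^2\big),
\end{aligned}
\end{align}
where
\begin{align*}
\ml{M}[g]=\tfrac12g_r\big(|\phi_t|^2+A\phi_r\cdot\phi_r\big)-g_t\phi_t\cdot\phi_r+\tfrac38(2g/r-g_r)r^{-2}A\phi\cdot\phi.
\end{align*}
We use two choices of $g$, both with values in $[0,1]$. The first is the concave function $g_1=L^{-1}\int_0^{\min\{r,aT_\sharp\}}\varpi\dd r'$. It satisfies $\ml{M}[g_1]\geqslant0$ everywhere, and in $B$
\begin{align}\label{Good1}
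\ml{M}[g_1]\gtrsim L^{-1}\varpi r\,|(z_t,z_r,z/r)|^2,\qquad g_1/r\lesssim L^{-1}\varpi\ln(2+r).
\end{align}
The second is $g_2=(1+y)/2$ in $\Sigma$, extended by $0$ and $1$. In $\Sigma$ we have $\partial_rg_2=1/(2\mu)$ and $D_3g_2=0$. The first two terms of $\ml{M}[g_2]$ therefore equal
\begin{align*}
\frac1{4\mu}\big(|\phi_t+\lambda_3\phi_r|^2+(A-\lambda_3^2)\phi_r\cdot\phi_r\big).
\end{align*}
Since $\lambda_3^2$ is the smaller eigenvalue of $A$, this form is nonnegative, and its kernel is spanned by $\mathsf r_3$. Hence $\ml{M}[g_2]\geqslant0$ outside $\Sigma$, and in $\Sigma$
\begin{align}\label{Good2}
\ml{M}[g_2]\geqslant C^{-1}\mu^{-1}(\phi_1^2+\phi_2^2+\phi_4^2)-CMr^{-1}|U^{(k-1)}|^2.
\end{align}

\emph{The incoming shear wave.} Let $r\geqslant at/2$, and put
\begin{align*}
\sE=|U^{(k-1)}|+|U^{(k)}|,\quad\sD=|P^{(k)}|+|\theta_r^{(k-1)}|+|\vartheta_r|,\quad\mathsf N=\big(r^{-1}+(k-1)|\partial U|\big)|U^{(k-1)}|.
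\end{align*}
Solving \eqref{Mom} for $X_r$, we find
\begin{align}\label{Ext-Ell}
\begin{aligned}
|\partial U^{(k-1)}|&\lesssim|U^{(k)}|+|\theta_r^{(k-1)}|+\mathsf N,\\
|\partial P^{(k-1)}|&\lesssim|P^{(k)}|+|\theta_r^{(k-1)}|+|S||U^{(k)}|+\mathsf N.
\end{aligned}
\end{align}
Thus the right sides of \eqref{Id-A} and \eqref{Id-B}, apart from the linear term $gr|P^{(k)}||\vartheta_r|$, are $O(r\,\mathsf G\,\sE)$, where
\begin{align*}
\mathsf G:=\big(Y+|\partial U|^2+\beta^2+t^{-4/3}\big)\sE+\big(|\partial U|+\beta\big)\sD.
\end{align*}
Likewise $F_k^2\lesssim\mathsf G\,\sE+o(1)\sD^2$. Write \eqref{Phi} as a first-order system and apply $\mathsf l_2$. Since $\mathsf e_2\cdot H=O(|S|)$, there is no linear thermal term, and
\begin{align}\label{Id-C}
\partial_t(\phi_2^2)+\partial_r(\lambda_2\phi_2^2)\lesssim r^{1/2}\,\mathsf G\,|\phi_2|.
\end{align}

\subsection{A slowly growing bound in the backward cone}
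Let $\delta>0$ be a small constant, depending only on $C_3$. Add to \eqref{Id-A} the identity \eqref{Id-B} with $g=\delta(g_1+g_2)$ or $g=\delta g_1$. In either case the resulting density satisfies $\mathfrak e\simeq r|U^{(k)}|^2$. The resulting flux $\mathfrak j$, without the heat flux, is bounded by $c_*\mathfrak e$ for a constant $c_*\geqslant2b$ that depends only on the material. Put
\begin{align*}
\chi:=\Big(1-\frac{\langle r\rangle+c_*t}{(c_*+3a/4)T}\Big)_+,\qquad T':=\frac{c_*+3a/4}{c_*+7a/8}\,T.
\end{align*}
Then $\chi\simeq1$ in $B_t$ for $t\leqslant T$. At points of the support of $\chi$ with $r\geqslant7at/8$ we have $t\leqslant T'$. By \eqref{B3} and \eqref{B4},
\begin{align}\label{Retard}
M(t)\lesssim\ln t,\qquad|w_3|\leqslant C_*\beta\ln t\leqslant1\qquad\mbox{for }t\leqslant T'.
\end{align}
For weights $\sigma_2\leqslant\sigma_1\leqslant1$ that are comparable to $1$ in $B$, we define, with sums over $k=1,2$,
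\begin{gather*}
\ml{E}(t):=\frac{\ep^2}\ell+\sup_{[t_0,t]}\sum\|\sigma_kU^{(k)}\|^2,\qquad\ml{D}(t):=\sum\int_{t_0}^t\big(\|\sigma_k\sD\|^2+\|\sigma_k\Delta\theta^{(k-1)}\|^2\big)\dd t',\\
\ml{K}(t):=L^{-1}\sum\int_{t_0}^t\|\varpi^{1/2}\partial U^{(k-1)}\|_B^2\dd t'.
\end{gather*}
Here $\sD$ is given by the same formula for all $r$.

\begin{prop}\label{Prop-Slow}
For $\sigma_k=\chi^{2k}$ and $t\leqslant T$, we have $\ml{E}(t)+\ml{D}(t)\leqslant C_*\ep^2t^{1/100}$.
\end{prop}
\begin{proof}
Take $g=\delta(g_1+g_2)$. We multiply the combined identity by $\sigma_k^2$, integrate and sum over $k$. Besides the energy, the left side controls
\begin{gather*}
\ml{D}_0=\sum\int\|\sigma_k\vartheta_r\|^2\dd t',\qquad\delta\ml{K}_0=\delta L^{-1}\sum\int\|\varpi^{1/2}(z_t,z_r,z/r)\|_B^2\dd t',\\
\delta\ml{G}=\delta\sum\iint_\Sigma\sigma_k^2\mu^{-1}(\phi_1^2+\phi_4^2)\dd r\dd t'.
\end{gather*}
We call a term \emph{negligible} if its integral is $o(1)(\ml{E}+\ml{D}+\ml{K})$.

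\medskip
\noindent\underline{Derivatives of $\chi$.} By the choice of $c_*$ these terms have a favorable sign, except for the heat flux. That term costs $|\partial_r\sigma_k|^2\vartheta^2\lesssim T^{-2}\chi^{4k-2}\vartheta^2$. Applying $\partial_t^{k-1}$ to the heat equation gives
\begin{align*}
c\,\vartheta=\divv\big(\kappa\nabla\theta^{(k-1)}+O(|z|)\big)+O\big(|\partial U||U^{(k-1)}|\big).
\end{align*}
We test with $\chi^{4k-2}\vartheta$ and obtain, with norms over the support of $\chi$,
\begin{align*}
\|\chi^{2k-1}\vartheta\|^2\lesssim\|\chi^{2k}\vartheta_r\|^2+\|\chi^{2k-2}\theta_r^{(k-1)}\|^2+\|\chi^{2k-2}(1+|\partial U|)U^{(k-1)}\|^2.
\end{align*}
The last term is $O((1+\rho)\ml{E})$, by \eqref{Retard} and Proposition \ref{Prop-Elliptic}. Hence
\begin{align}\label{Edge}
\int_{t_0}^t\|\vartheta\,\partial_r\chi^{2k}\|^2\dd t'\lesssim T^{-1}(\ml{E}+\ml{D}),
\end{align}
which is negligible.

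\medskip
\noindent\underline{Recovery of $\ml{D}$ and $\ml{K}$.} Apply Proposition \ref{Prop-Diss} with $\sigma=\varsigma\sigma_k$, where $\varsigma$ is given by \eqref{Time-Cut}. This time we use the term $\|\nabla\Theta_t\|$. On the two end intervals we bound $\|\sigma_kP^{(k)}\|^2$ by $\ml{E}$. With \eqref{Lap}, \eqref{Basic}, \eqref{Edge} and \eqref{Ell-b}, this yields
\begin{align}\label{Recover}
\ml{D}\lesssim\ml{E}+\ml{D}_0+\sum\int\|\sigma_kF_k\|^2\dd t',\qquad\ml{K}\lesssim\ml{K}_0+\ml{D}.
\end{align}
The linear term in \eqref{Id-B} contributes $O(\delta\ml{D})$. We fix $\delta$ so small that it is absorbed. It remains to estimate the nonlinear terms, including $F_k^2$.

\medskip
\noindent\underline{Nonlinear terms in $B$.} Put $\mathsf Z=|\partial U|+|\partial U^{(1)}|$. By \eqref{Int-Point} and \eqref{Good1}, these terms are bounded by a constant times
\begin{align*}
\big(q\varpi^{1/2}+\ep^2\varpi+\ep L^{-1}\varpi\big)\mathsf Z^2+\ep\varpi^{1/2}\big(|\partial P^{(k-1)}|+|\vartheta_r|\big)\mathsf Z.
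\end{align*}
We use \eqref{Ell-a}--\eqref{Ell-c} and $\int q^2\dd t'\leqslant\ep^2$. The integral is at most a constant times
\begin{align*}
\ep L^{1/2}(\ml{E}\ml{K})^{1/2}+(\ep^2L+\ep)\ml{K}+\ep L^{1/2}\ml{K}^{1/2}(\ml{D}+\ep^2L\ml{K})^{1/2}.
\end{align*}
This is negligible, because $\ep^2L=o(1)$.

\medskip
\noindent\underline{Nonlinear terms outside $B\cup\Sigma$.} Here $Y+|\partial U|^2+\beta^2+t^{-4/3}\lesssim\rho$. Hence $\mathsf G\,\sE\lesssim\rho\,\sE^2+\rho^{1/2}\sD\,\sE$, which is negligible by \eqref{Rate}.

\medskip
\noindent\underline{Nonlinear terms in $\Sigma$.} Only times $t\leqslant T'$ occur. The terms without a factor $w_3$ are treated as in the previous step, and so is the last term of \eqref{Good2}. For the others we return to $Q$, and use \eqref{Ext-Ell} together with
\begin{align*}
|P^{(k)}|\lesssim r^{-1/2}(|\phi_1|+|\phi_4|)+|\vartheta|+(|S|+r^{-1})\sE.
\end{align*}
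By \eqref{Retard}, up to negligible terms they are bounded by a constant times
\begin{align*}
\beta|w_3|\sE^2+|w_3|r^{-1/2}(|\phi_1|+|\phi_4|)\sE+|w_3|\big(|\vartheta|+|\theta_r^{(k-1)}|\big)\sE+(k-1)w_3^2|U^{(1)}|\sE.
\end{align*}
Recall that $|w_3|\leqslant C_*\beta/\mu$. Let $\nu>0$ be small.
\begin{itemize}
\item The first term contributes at most $C_*\int\beta^2M\ml{E}$.
\item The second is at most $\nu\mu^{-1}r^{-1}(\phi_1^2+\phi_4^2)+C_*\beta^2\mu^{-1}\sE^2$. It contributes $\nu\ml{G}+C_*\int\beta^2M\ml{E}$.
\item For the third we use $\int_\Sigma w_3^2\dd r\leqslant C_*\beta^2M$, and the inequality $r|g|^2\lesssim\|g\|^2+\|g_r\|^2$ on $r\geqslant at/2$ for $g=\sigma_k\vartheta$ and $g=\sigma_k\theta_r^{(k-1)}$. By \eqref{Edge} it contributes $\nu(\ml{E}+\ml{D})+C_*\int\beta^2M\ml{E}$.
\item For the fourth, \eqref{B5} and \eqref{Flux} give $\|U^{(1)}\|^2_\Sigma\leqslant C_*\ep^2M$. It contributes $C_*\int\beta^2(M\ml{E}+\ep^2M^4)$.
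\end{itemize}
Taking $\nu\ll\delta$, we arrive at
\begin{align*}
\ml{E}(t)+\ml{D}(t)+\ml{K}(t)\leqslant C_*\ep^2+C_*\int_{t_0}^{t}\mathbf 1_{\{t'\leqslant T'\}}\beta^2M\big(\ml{E}+\ep^2M^3\big)\dd t'.
\end{align*}
By \eqref{Rate} and \eqref{Retard}, the integral of $\beta^2M$ over this range is $O(1+\ln\ln t)$. Gronwall's inequality gives the bound $C_*\ep^2(\ln t)^{C_*}$, which implies the assertion.
\end{proof}

\subsection{Smallness away from the shear front}
\begin{prop}\label{Prop-Small}
We have $\ml{I}(T)=o(1)\ep$. In particular, \eqref{B2} is improved.
\end{prop}
\begin{proof}
Denote the quantities in Proposition \ref{Prop-Slow} by $\ml{E}^\flat$ and $\ml{D}^\flat$. Put $\zeta=(r-at)t^{-9/10}$ and $\Lambda=\{|\zeta|\leqslant1\}$. Let $\omega(\zeta)$ be smooth, even and nondecreasing in $|\zeta|$, with $\omega=0$ for $|\zeta|\leqslant\frac12$ and $\omega=1$ for $|\zeta|\geqslant1$. Then $\omega$ vanishes on $\Sigma$ and equals $1$ on $B$. Let $\Phi(\zeta)$ be smooth, bounded and nondecreasing, with $\Phi=0$ for $\zeta\leqslant-2$ and $\Phi'=1$ for $|\zeta|\leqslant1$.

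We repeat the previous proof with $\sigma_k=\chi^{2k}\omega$ and $g=\delta g_1$. We also add \eqref{Id-C} multiplied by $N\chi^{4k}\Phi$, where $N$ is a large constant depending only on $C_3$. Since $D_2\chi\leqslant0$ and $D_2\Phi\leqslant-at^{-9/10}\Phi'$, we gain the term
\begin{align}\label{Ghost}
aNt^{-9/10}\chi^{4k}\phi_2^2\,\mathbf 1_\Lambda
\end{align}
on the left side. All nonlinear terms that carry the weight $\sigma_k^2$ are negligible as before. The same holds for the right side of \eqref{Id-C} outside $\Lambda$, where $\omega=1$. The term \eqref{Edge} is $O(T^{-1}(\ml{E}^\flat+\ml{D}^\flat))=o(1)\ep^2$. All new terms are supported in $\Lambda$, where \eqref{Retard} applies.

Consider first the derivatives of $\omega$. We have $(\partial_t+a\partial_r)\omega^2=-\frac9{10}t^{-1}\zeta(\omega^2)'\leqslant0$, so only $(\mathfrak j-a\mathfrak e)\partial_r\omega^2$ matters. Freeze the coefficients at $U=0$ and omit the terms with $z/r$. Then the shear part of $\mathfrak j-a\mathfrak e$ is a bounded multiple of $(\phi_t^s+a\phi_r^s)^2$. Therefore, with the heat flux included,
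\begin{align*}
|(\mathfrak j-a\mathfrak e)\partial_r\omega^2|\lesssim t^{-9/10}\big(\phi_2^2+r\sD^2+rt^{-1/3}\sE^2\big)\mathbf 1_\Lambda.
\end{align*}
The first term is absorbed by \eqref{Ghost} if $N$ is large. In \eqref{Recover}, the derivatives of $\omega$ add $O\big(\int t^{-9/5}(\ml{E}^\flat+\partial_t\ml{D}^\flat)\dd t\big)$.

It remains to treat the right side of \eqref{Id-C} in $\Lambda$. By \eqref{Retard},
\begin{align*}
\mathsf G\lesssim\big(Y^2\sE+Y\sD\big)+\big(Y\sE+C_*t^{-1}(\ln t)^2\sE+C_*t^{-1/2}(\ln t)\sD\big)=:\mathsf G_1+\mathsf G_2.
\end{align*}
For $\mathsf G_1$ we use $|\phi_2|\lesssim r^{1/2}\sE$. For $\mathsf G_2$ we use
\begin{align*}
r^{1/2}\mathsf G_2|\phi_2|\leqslant\nu t^{-9/10}\phi_2^2+\nu^{-1}t^{9/10}r\,\mathsf G_2^2,
\end{align*}
and absorb the first term by \eqref{Ghost}. Since $Y\lesssim t^{-1/2}\ml{Y}$, everything that is left in $\Lambda$ is bounded by
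\begin{align*}
C_*\int_{t_0}^{T}\mathbf 1_{\{t\leqslant T'\}}\,t^{-1/20}\big((\ml{Y}^2+t^{-1})\ml{E}^\flat+\partial_t\ml{D}^\flat\big)\dd t\leqslant C_*\ep^2t_0^{-1/30}=o(1)\ep^2.
\end{align*}
Here we summed over dyadic time intervals, using Proposition \ref{Prop-Slow}, \eqref{B5} and \eqref{Retard}.

At $t=t_0$, the quantities $\|\omega U^{(k)}\|^2$ and $\int\Phi\phi_2^2\dd r$ are $o(1)\ep^2$, by \eqref{Rad} and the decay of the linear potential part. Also $\ep^2/\ell=o(1)\ep^2$. We conclude that $\ml{E}(T)+\ml{D}(T)+\ml{K}(T)=o(1)\ep^2$. By Proposition \ref{Prop-Elliptic}, this sum controls $\ml{I}(T)^2$.
\end{proof}

\section{Formation of the shock}\label{Sec-Proof}
\begin{proof}[Proof of Theorem \ref{Thm-Profile}]
By Propositions \ref{Prop-Shear}, \ref{Prop-Damp} and \ref{Prop-Small} and continuity, \eqref{B1}--\eqref{B5} hold for $t_0\leqslant t<\min\{T_\ep,T_\sharp\}$. On this interval \eqref{Mu} gives
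\begin{align}\label{Mu-Final}
0<\widehat\mu(t,y)=1+\tau(t)\,\mathfrak s(y)+o(1),\qquad|y|\leqslant1.
\end{align}

We claim that $M(t)\to\infty$ as $t\to T_\ep$ if $T_\ep\leqslant T_\sharp$. Suppose that $M$ stays bounded. By \eqref{B1} the solution stays small. The usual energy estimate for \eqref{Main} shows that the $H^m$ energy $E_m$ of $(u_t,\nabla u,\theta)$, with $m\geqslant5$, satisfies
\begin{align*}
E_m'\leqslant C_m\big(1+\|\partial U\|_{L^\infty}^2\big)E_m.
\end{align*}
In $\Omega$ we have $|\partial U|\leqslant C_*M+\ml{Y}$, which is square integrable in time. In $B$, the proof of Proposition \ref{Prop-Elliptic}, \eqref{B2} and the logarithmic Sobolev inequality give
\begin{align*}
\|\partial U\|^2_{L^\infty(B)}\lesssim\|(U_t,\theta_r)\|^2_{L^\infty(B)}\lesssim\ln(\mathrm e+E_m).
\end{align*}
So $E_m$ stays bounded and the solution extends beyond $T_\ep$. This contradiction proves the claim.

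If $T_\ep\leqslant T_\sharp$, it follows that $\inf\widehat\mu=0$. Since $\inf\mathfrak s=-1/\tau_*(f)$, the relation \eqref{Mu-Final} gives $\tau(T_\ep)\geqslant(1-o(1))\tau_*(f)$. This proves the lower bound.

Now let $\tau_*(f)\leqslant K/(2\ell)$. Then $\inf\mathfrak s\leqslant-2\ell/K$, while $|\mathfrak s|\leqslant C$ for $|y|\geqslant1$. So the infimum is attained in $[-1,1]$, and \eqref{Mu-Final} forces $\tau(t)\leqslant(1+o(1))\tau_*(f)<K/\ell$. Hence $T_\ep<T_\sharp$. The upper bound follows, because $\ep^2\ln t_0\to0$ as $\ep\to0$.

The first part of \eqref{Shock} follows from \eqref{B1} and the local theory on $[0,t_0]$. For the second, choose $t_j\to T_\ep$ and $y_j$ with $1/\mu(t_j,y_j)=M(t_j)\to\infty$. By \eqref{Steep}, $|f'(y_j)|\geqslant\ell/C$. Proposition \ref{Prop-Shear} then gives $|w_3|\gtrsim\beta M$ at these points, whereas the other $w_i$ are $O(\beta M^{1/3})$. Since
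\begin{align*}
\partial_r\rott u=\partial_r(X^s+Z^s)=\sum_i\mathsf e_i^sw_i+O(|U|/r)
\end{align*}
and $\mathsf e_3^s$ is close to $1$, the gradient of $\rott u$ is unbounded.
\end{proof}

\section{Final remarks}
We have shown that small data global existence fails for generic isotropic thermoelastic materials in the plane, and that $\exp(c\,\ep^{-2})$ is the optimal lifespan bound for equivariant data. Three questions are not settled here.

First, our lower bound is proved only for equivariant data. Second, the blow-up result requires a sufficiently concentrated shear profile. A shear wave heats the body quadratically, and formally this acts back on the wave at the same order as its steepening. Concentration makes the steepening dominant, and we do not know whether a broad profile can survive for all time. Third, for the exceptional materials with $\mm=0$ we obtain only the lower bound in Theorem \ref{Thm-Main}(i).

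\begin{thebibliography}{99}
\bibitem{Al1} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I. \emph{Invent. Math.} 145 (2001), 597--618.
\bibitem{Al2} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions II. \emph{Amer. J. Math.} 123 (2001), 1071--1101.
\bibitem{BC} P.M. Bies, T. Cie\'slak, M. Fuest, J. Lankeit, B. Muha, S. Trifunovi\'c, Existence, uniqueness, and long-time asymptotic behavior of regular solutions in multidimensional thermoelasticity. arXiv:2507.20794.
\bibitem{CT} W. Chen, H. Takeda, Large-time asymptotic behaviors for the classical thermoelastic system. arXiv:2206.08602.
\bibitem{Ch} D. Christodoulou, \emph{The Formation of Shocks in 3-Dimensional Fluids}. European Mathematical Society, 2007.
\bibitem{DH} C.M. Dafermos, L. Hsiao, Development of singularities in solutions of the equations of nonlinear thermoelasticity. \emph{Quart. Appl. Math.} 44 (1986), 463--474.
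\bibitem{Hor} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}. Springer, 1997.
\bibitem{Ho} A. Hoshiga, The asymptotic behaviour of the radially symmetric solutions to quasilinear wave equations in two space dimensions. \emph{Hokkaido Math. J.} 24 (1995).
\bibitem{HM} W.J. Hrusa, S.A. Messaoudi, On formation of singularities in one-dimensional nonlinear thermoelasticity. \emph{Arch. Rational Mech. Anal.} 111 (1990), 135--151.
\bibitem{HT} W.J. Hrusa, M.A. Tarabek, On smooth solutions of the Cauchy problem in one-dimensional nonlinear thermoelasticity. \emph{Quart. Appl. Math.} 47 (1989), 631--644.
\bibitem{JR} S. Jiang, R. Racke, \emph{Evolution Equations in Thermoelasticity}. Chapman \& Hall/CRC, 2000.
\bibitem{Jo} F. John, Formation of singularities in one-dimensional nonlinear wave propagation. \emph{Comm. Pure Appl. Math.} 27 (1974), 377--405.
\bibitem{Ka} S. Kawashima, \emph{Systems of a Hyperbolic-Parabolic Composite Type, with Applications to the Equations of Magnetohydrodynamics}. Thesis, Kyoto University, 1983.
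\bibitem{KSS} M. Keel, H.F. Smith, C.D. Sogge, Almost global existence for some semilinear wave equations. \emph{J. Anal. Math.} 87 (2002), 265--279.
\bibitem{MS} J. Metcalfe, C.D. Sogge, Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods. \emph{SIAM J. Math. Anal.} 38 (2006), 188--209.
\bibitem{PR} G. Ponce, R. Racke, Global existence of small solutions to the initial value problem for nonlinear thermoelasticity. \emph{J. Differential Equations} 87 (1990), 70--83.
\bibitem{R1} R. Racke, On the Cauchy problem in nonlinear 3-d-thermoelasticity. \emph{Math. Z.} 203 (1990), 649--682.
\bibitem{R2} R. Racke, Blow-up in non-linear three-dimensional thermoelasticity. \emph{Math. Methods Appl. Sci.} 12 (1990), 267--273.
\bibitem{Sl} M. Slemrod, Global existence, uniqueness, and asymptotic stability of classical smooth solutions in one-dimensional non-linear thermoelasticity. \emph{Arch. Rational Mech. Anal.} 76 (1981), 97--133.
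\bibitem{Sp} J. Speck, Shock formation for 2D quasilinear wave systems featuring multiple speeds: blowup for the fastest wave, with non-trivial interactions up to the singularity. arXiv:1701.06728.
\bibitem{XZ} Y. Xu, Y. Zhou, The global solutions to nonlinear thermoelastic systems under a null condition. arXiv:2611.27629.
\end{thebibliography}
\end{document}
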